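\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\X}{\mathcal X}
\newcommand{\Xreg}{\mathcal X_{\mathrm{reg}}}
\newcommand{\Heat}{\mathsf H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\divz}{\operatorname{div}_0}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Gin}{\mathrm{Gin}}
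\newcommand{\loc}{\mathrm{loc}}

\title[Complex zeros of high derivatives]{Complex zeros of high derivatives. The local limit and the absence of crystallization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Repeated differentiation pushes the zeros of a real-rooted polynomial towards a local arithmetic progression. We determine what it does, on the scale of the spacing between neighboring zeros, when the roots fill a planar region. Let \(P_n\) be polynomials of degree \(n\) whose roots follow a planar density down to that scale, and let \(m/n\to\alpha\in[0,1)\). We prove that the bulk local statistics of the zeros of \(P_n^{(m)}\) are obtained from those of the roots by an explicit transformation of stationary point processes. It is the heat flow, run for a complex time \(\tau\) equal to the complex dilatation of the saddle map. Neither randomness nor symmetry is assumed. The transformation is invertible, so there is no universal local limit, and the zeros form a lattice only if the roots did. Independent roots give a new family of point processes, for which the limiting variance of radial linear statistics exceeds the Poisson value by the factor \((1+|\tau|^2)/(1-|\tau|^2)\).
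\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\begingroup\small\tableofcontents\endgroup

\section{Introduction}\label{sec:intro}
By Rolle's theorem the zeros of a real-rooted polynomial interlace with those of its derivative, and repeated differentiation evens out the gaps between them; see \cite{FR,PS,GK}. This effect is known as \emph{crystallization}. The local pattern that emerges is an arithmetic progression, whatever the fine arrangement of the original roots was.

This paper solves the corresponding problem for polynomials \(P_n\) of degree \(n\) whose roots have a limiting planar density. Let \(C\) be the Cauchy transform of that density, and suppose that near a point \(w\), on the scale \(n^{-1/2}\), the roots look like a stationary point process \(\PP_w\). We show that, throughout a region called the bulk, the zeros of the derivative of order \(\alpha n\) near the point \(T(w)\) look like
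\begin{equation}\label{eq:summary}
 \Heat_{\tau(w)}\PP_w,\qquad\text{where}\quad
 T(w)=w-\frac{\alpha}{C(w)},\qquad \tau=\frac{\bar\partial T}{\partial T}.
\end{equation}
Here \(\Heat_\tau\) is a transformation of point processes induced by the heat flow, and its inverse is \(\Heat_{-\tau}\). Thus in the plane the local pattern of the roots is never forgotten.

Our starting point is the work of H\"agg and Shapiro \cite{HS}. They control the individual zeros of \((P^n)^{(m)}\) by moving the contour in Cauchy's formula through a single saddle of a logarithmic landscape. In their setting the saddle stays away from the roots and its contribution has no zeros. For a planar density the saddle lies among the roots, and the width of its Gaussian window is comparable to their spacing. The contribution of one saddle then has zeros, and these are the zeros we describe.

\subsection{The landscape and the saddle map}
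We write \(\divz F\) for the zero-counting measure of an entire function \(F\), \(D(a,r)\) for an open disk, \(\mathrm d^2w\) for area measure, and \(\partial,\bar\partial\) for the Wirtinger derivatives.

Throughout, \(\mu=\rho\dd^2w\) is a compactly supported probability measure. Its density \(\rho\) is bounded, and it is locally H\"older continuous on an open set \(O\) whose complement has zero area. Put
\[
 U(w)=\int\log|w-x|\dd\mu(x),\qquad C(w)=2\partial U(w)=\int\frac{\dd\mu(x)}{w-x}.
\]
By elliptic regularity, \(C\in W^{1,q}_{\loc}\) for every finite \(q\). The function \(U\) is continuously differentiable on \(\C\) and twice continuously differentiable on \(O\).

Fix \(0<\alpha<1\). As in \cite{BHS,HS}, the \emph{logarithmic landscape} at an observation point \(z\) is
\[
 L_z(w)=U(w)-\alpha\log|w-z|.
\]
Its critical points are the solutions of \(T(w)=z\), where \(T\) is the \emph{saddle map} in \eqref{eq:summary}. A point \(w\in O\) is a \emph{separating saddle} if it is a nondegenerate saddle of \(L_z\) for \(z=T(w)\), and some piecewise smooth cycle winding once about \(z\) has the form
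\begin{equation}\label{eq:contour}
 NI+\gamma .
\end{equation}
Here \(N\) is a nonzero integer, \(I\) is a segment centered at \(w\) on which \(L_z\) has a unique and nondegenerate maximum at \(w\), and \(\gamma\) is a chain in \(\{L_z<L_z(w)\}\).

Let \(\Omega\) be the set of separating saddles. By Proposition~\ref{prop:full}, \(\Omega\) is open and \(T\) maps it diffeomorphically onto a set of full measure in \(\C\). So almost every observation point has exactly one separating saddle. For \(\alpha=0\) we put \(\Omega=O\cap\{C\ne0\}\) and \(T(w)=w\). The \emph{bulk} is
\[
 \Omega_+=\Omega\cap\{\rho>0\}.
\]
The Jacobian \(J=|\partial T|^2-|\bar\partial T|^2\) is positive on \(\Omega\), and therefore \(|\tau|<1\) there. We also use the scale factors
\[
 \lambda=\sqrt{\pi\rho},\qquad \sigma=\sqrt{1-|\tau|^2}\;\partial T,\qquad |\sigma|^2=J.
\]

\subsection{The heat transform of a stationary point process}
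Let \(\X\) be the space of \emph{configurations}, that is, locally finite sums of unit point masses in \(\C\), with the vague topology. The translate of \(\xi\in\X\) by \(y\) is written \(\xi+y\). An entire function \(F\) is \emph{regular} if
\[
 r^{-2}\log|F(r\zeta)|\longrightarrow\tfrac12|\zeta|^2\quad\text{in }L^1_{\loc}(\C)\quad(r\to\infty).
\]
This is completely regular growth of order two with constant indicator. Let \(\Xreg\) be the set of divisors of regular functions; all of them have asymptotic density \(1/\pi\). A \emph{regular process} is a translation-invariant probability measure on \(\X\) carried by \(\Xreg\).

For \(|\tau|<1\), put \(s=\sqrt{1-|\tau|^2}\) and
\begin{equation}\label{eq:V}
 (V_\tau F)(\zeta)=\sqrt{\frac s{2\pi}}\;e^{\bar\tau\zeta^2/2}
 \int_\R F\bigl(s\zeta+i\sqrt\tau\,x\bigr)e^{-x^2/2}\dd x,
 \qquad S_\tau a=\frac{a+\tau\bar a}{s}.
\end{equation}
Up to a dilation and a zero-free factor, \(V_\tau\) is the heat operator \(\exp(-\tau\partial^2/2)\). The real-linear map \(S_\tau\) preserves area, and its inverse is \(S_{-\tau}\).

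\medskip
We now state the three main results.

\begin{theorem}[The heat transform]\label{thm:heat}
Let \(\PP\) be a regular process and \(|\tau|<1\). For \(\xi\in\Xreg\), choose measurably a regular function \(F_\xi\) with divisor \(\xi\).

\smallskip\noindent
{\rm(i)} Let \(\xi\) have law \(\PP\), and let \(Y_\ell\) be independent of \(\xi\) and uniform in \(D(0,\ell)\). As \(\ell\to\infty\), the law of \(\divz V_\tau F_\xi+Y_\ell\) converges in total variation to a regular process \(\Heat_\tau\PP\). The limit does not depend on the choice of \(F_\xi\).

\smallskip\noindent
{\rm(ii)} One has \(\Heat_0\PP=\PP\) and \(\Heat_{-\tau}\Heat_\tau\PP=\PP\).

\smallskip\noindent
{\rm(iii)} The probability of having a nonzero period is the same under \(\PP\) and \(\Heat_\tau\PP\). So is the probability of being a translate of a lattice.
\end{theorem}

\subsection{The local limit}
Let \(P_n\) be monic polynomials of degree \(n\) with roots in a fixed compact set, and suppose that \(\mu_n=n^{-1}\divz P_n\) converges weakly to \(\mu\). Let \(m_n/n\to\alpha\in[0,1)\). For \(w\in\Omega_+\), magnify the roots near \(w\) and the zeros of the derivative near \(T(w)\):
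\[
 \xi_n(w)=\sum_{P_n(x)=0}\delta_{\lambda(w)\sqrt n\,(x-w)},\qquad
 \eta_n(w)=\sum_{P_n^{(m_n)}(x)=0}\delta_{\lambda(w)\sqrt n\,(x-T(w))/\sigma(w)}.
\]
Zeros are repeated according to multiplicity. We say that \(\xi_n\) has the \emph{local limit} \((\PP_w)\), a measurable family of probability measures on \(\X\), if
\begin{equation}\label{eq:local}
 \int\varphi(w)\,\Phi(\xi_n(w))\dd^2w\longrightarrow
 \int\varphi(w)\int\Phi\dd\PP_w\dd^2w
\end{equation}
for all continuous \(\varphi\) with compact support in \(\Omega_+\) and all bounded continuous \(\Phi\) on \(\X\). The same definition applies to \(\eta_n\).

Fix a smooth radial probability density \(\psi\) supported in the unit disk, and put \(\psi_r(\zeta)=r^{-2}\psi(\zeta/r)\). Our only assumption on the fine arrangement of the roots is that they follow \(\rho\), in mean square, on large multiples of their spacing:
\begin{equation}\label{eq:law}
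 \liminf_{r\to\infty}\ \limsup_{n\to\infty}\
 \bigl\|\psi_{r/\sqrt n}*\mu_n-\rho\bigr\|_{L^2(E)}=0
 \qquad\text{for every compact }E\subset\Omega_+.
\end{equation}

\begin{theorem}[The local limit of a high derivative]\label{thm:main}
Assume \eqref{eq:law}.

\smallskip\noindent
{\rm(i)} Every subsequence of \(\xi_n\) has a further subsequence with a local limit. For every such limit, \(\PP_w\) is a regular process for almost every \(w\in\Omega_+\).

\smallskip\noindent
{\rm(ii)} If \(\xi_n\) has the local limit \((\PP_w)\), then \(\eta_n\) has the local limit \((\Heat_{\tau(w)}\PP_w)\).

\smallskip\noindent
{\rm(iii)} Conversely, if \(\eta_n\) has the local limit \((\QQ_w)\), then \(\xi_n\) has the local limit \((\Heat_{-\tau(w)}\QQ_w)\). In particular, the zeros of \(P_n^{(m_n)}\) converge locally to translates of lattices if and only if the roots of \(P_n\) do.
\end{theorem}

\begin{remark}
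For \(\alpha=0\) the bulk has full \(\mu\)-measure, because \(\pi\rho=\bar\partial C\) vanishes almost everywhere on \(\{C=0\}\). The theorem then says that \(o(n)\) differentiations leave all local statistics unchanged. For a radial density and any \(\alpha\), the bulk accounts for all but \(o(n)\) zeros of the derivative; see Example~\ref{ex:radial}. In general a positive proportion of the zeros may concentrate on a set of zero area, such as a curve along which two saddles compete. We make no claim about those zeros, or about the endpoint \(\alpha=1\).
\end{remark}

\subsection{Random roots}
Let \(\Poi\) and \(\Gin\) be the Poisson process and the infinite Ginibre process of intensity \(1/\pi\). For random polynomials, a local limit \emph{in probability} means that \eqref{eq:local} holds in probability. A hat on a function denotes its unitary Fourier transform.

\begin{theorem}[Random roots and amplified fluctuations]\label{thm:random}
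Let \(m_n/n\to\alpha\in[0,1)\).

\smallskip\noindent
{\rm(i)} If the roots of \(P_n\) are independent with law \(\mu\), then \(\eta_n\) has the local limit \((\Heat_{\tau(w)}\Poi)\) in probability. If \(P_n\) is the characteristic polynomial of a complex Ginibre matrix, scaled so that \(\mu\) is uniform on the unit disk, the same holds with \(\Gin\) in place of \(\Poi\).

\smallskip\noindent
{\rm(ii)} Let \(\eta\) have law \(\Heat_\tau\Poi\), and let \(\varphi\) be real, smooth, and compactly supported. As \(r\to\infty\),
\[
 \frac1r\left(\int\varphi(x/r)\dd\eta(x)-\frac{r^2}\pi\int\varphi\dd^2x\right)
\]
converges in distribution to a centered Gaussian variable with variance
\begin{equation}\label{eq:variance}
 \frac1\pi\int\left(\frac{1-|\tau|^2}{|1+\tau\bar k/k|^2}\right)^{2}|\widehat\varphi(k)|^2\dd^2k .
\end{equation}
In particular, the processes \(\Heat_\tau\Poi\) are pairwise distinct. For radial \(\varphi\), the variance \eqref{eq:variance} is the Poisson value \(\pi^{-1}\|\varphi\|_2^2\) multiplied by
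\[
 \frac{1+|\tau|^2}{1-|\tau|^2}.
\]
\end{theorem}

For roots drawn uniformly from the unit disk, \(\tau(w)=\alpha/\bar w^2\) on the annulus \(\sqrt\alpha<|w|<1\). The last factor is then at least \((1+\alpha^2)/(1-\alpha^2)\), which is unbounded as \(\alpha\uparrow1\). In this sense differentiation makes independent complex roots more disordered.

\subsection{Short literature survey}
On the real line, Farmer and Rhoades \cite{FR} proved crystallization for a class of entire functions of order one. Pemantle and Subramanian \cite{PS} proved it for the entire function whose zeros form a Poisson process, and Gorin and Kleptsyn \cite{GK} obtained lattice limits for derivatives of real-rooted polynomials. Theorem~\ref{thm:random} answers the planar counterpart of the question in \cite{PS}, with the opposite outcome.

For complex roots and a linear number of derivatives, earlier work concerns the macroscopic distribution. O'Rourke and Steinerberger \cite{OS} and Hoskins and Kabluchko \cite{HK} predicted it in the radial case, and \cite{OS} raises the possibility that the irregularities of a finite configuration are amplified. The prediction is a theorem for polynomials with independent coefficients \cite{FY}, for certain deterministic radial arrays \cite{NV,HP}, and for independent rotationally invariant roots \cite{OR}; see also \cite{Ja}. Hall, Ho, Jalowy, and Kabluchko \cite{HHJK1} introduced \(T\) as a transport map. Zhu \cite{Zhu} proved that \(o(n)\) derivatives preserve the limiting distribution of independent roots. On finer scales, the roots of a random polynomial are known to pair with its critical points \cite{Ha,KS}. We know of no earlier local limit theorem for a linear number of derivatives of a polynomial with independent planar roots, even for the uniform law on a disk.

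We borrow several ideas. The landscape, the min--max choice of the contour, and the separation of critical heights come from \cite{BHS,HS}; Section~\ref{sec:landscape} adapts them to a nonharmonic landscape. The operators \(V_\tau\) belong to the metaplectic representation on the Bargmann--Fock space \cite{Fo}. They were applied to zeros in \cite{HHJK2}, where it is shown that they preserve the law of the planar Gaussian analytic function. The algebraic identities of Lemma~\ref{lem:V} are known from these sources. Definition \eqref{eq:local} is convergence of the tagged empirical field of \cite{LS}. The contributions here are the transform \(\Heat_\tau\) of general regular processes, the proof that it governs repeated differentiation, and the analysis of \(\Heat_\tau\Poi\).

\subsection{Structure of the paper}
Section~\ref{sec:landscape} constructs the contours, and Section~\ref{sec:heat} constructs the heat transform. Section~\ref{sec:local} evaluates Cauchy's integral near most points of the bulk. A maximal inequality supplies the domination needed there, and invertibility of \(V_\tau\) rules out cancellation. Section~\ref{sec:random} treats random roots.

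We use the following standard facts \cite[Theorem~4.1.9]{Ho}. A sequence of subharmonic functions on \(\C\) that is locally uniformly bounded above either tends locally uniformly to \(-\infty\) or has a subsequence converging in \(L^1_{\loc}\). If \(u_n\to u\) in \(L^1_{\loc}\), with \(u_n\) and \(u\) subharmonic, then \(\limsup_n\sup_E(u_n-g)\le\sup_E(u-g)\) for compact \(E\) and continuous \(g\) (Hartogs' lemma). The letter \(K\) denotes constants that may change from line to line.

\section{The logarithmic landscape and its separating saddles}\label{sec:landscape}
In this section \(0<\alpha<1\).

\subsection{The Hessian and persistent contours}
At a point \(w\in O\) with \(C(w)\ne0\), put \(A=\partial C\) and \(p=C^2/\alpha\). Since \(\bar\partial C=\lambda^2\), we have, locally uniformly in \(w\),
\begin{equation}\label{eq:taylor}
 U(w+h)=U(w)+\Ree\bigl(Ch+\tfrac12Ah^2\bigr)+\tfrac12\lambda^2|h|^2+o(|h|^2).
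\end{equation}
The quadratic part of \(L_{T(w)}\) at \(w\) is therefore
\[
 Q_w(h)=\tfrac12\lambda^2|h|^2+\tfrac12\Ree\bigl((A+p)h^2\bigr).
\]
On the other hand,
\begin{equation}\label{eq:DT}
 \partial T=\frac{A+p}p,\qquad \bar\partial T=\frac{\lambda^2}p,\qquad
 J=\frac{|A+p|^2-\lambda^4}{|p|^2}.
\end{equation}
Thus the critical point \(w\) is nondegenerate exactly when \(J(w)\ne0\), and it is a nondegenerate saddle exactly when \(J(w)>0\). In the latter case \(\tau=\lambda^2/(A+p)\).

\begin{lemma}[Persistence]\label{lem:persist}
Let \(w_0\in\Omega\). There are a unit vector \(\nu\) and \(c>0\) such that \(Q_w(\nu)\le-4c\) for \(w\) near \(w_0\). For every sufficiently small \(\delta>0\), and then every sufficiently small disk \(D\) centered at \(w_0\), there is a compact set \(\Gamma\), disjoint from \(T(\overline D)\), with the following property. For each \(w\in\overline D\),
\begin{equation}\label{eq:gap}
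 \max_\Gamma L_{T(w)}<L_{T(w)}(w),
\end{equation}
and there is a cycle \(N[w-\delta\nu,w+\delta\nu]+\gamma_w\) winding once about every point of a fixed neighborhood of \(T(\overline D)\). Here \(N\ne0\) is fixed, and the chains \(\gamma_w\) lie in \(\Gamma\) and have bounded length. In particular, \(\Omega\) is open.
\end{lemma}
\begin{proof}
Take the cycle \eqref{eq:contour} for \(w_0\), and let \(\nu\) be the direction of \(I\). Then \(Q_{w_0}(\nu)<0\), which gives the first assertion. Shorten \(I\) to \([w_0-\delta\nu,w_0+\delta\nu]\), adding the removed parts to \(\gamma\). Let \(\Gamma\) be a compact neighborhood of \(\gamma\) on which \(L_{T(w_0)}<L_{T(w_0)}(w_0)\). For \(w\) near \(w_0\), translate \(I\) by \(w-w_0\) and join the old endpoints to the new ones by segments in \(\Gamma\). The strict inequality and the winding number persist by continuity.
\end{proof}

\subsection{Almost every observation point has one separating saddle}
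\begin{proposition}\label{prop:full}
The map \(T\) is a diffeomorphism of \(\Omega\) onto an open set whose complement has zero area.
\end{proposition}
\begin{proof}
Since \(J>0\) on \(\Omega\), the first assertion only requires injectivity. Let \(w\ne w'\) be separating saddles for the same \(z\), with \(L_z(w')\le L_z(w)\). The difference of their cycles lies in \(\{L_z\le L_z(w)\}\), has winding number zero about \(z\), and coincides with \(NI\) near \(w\). Its winding number is nonzero on one side of \(I\) near \(w\). That side belongs to a bounded complementary component not containing \(z\), where \(L_z\le L_z(w)\) by the maximum principle. This is impossible, since a saddle has ascending directions on both sides of \(I\).

We next discard a null set of observation points. On \(\{C\ne0\}\) the map \(T\) belongs to \(W^{1,q}_{\loc}\) with \(q>2\), so it maps null sets to null sets. Together with Sard's theorem, this shows that for almost every \(z\) all critical points of \(L_z\) lie in \(O\) and are nondegenerate. They form a compact set, because \(C\) is bounded and \((w-z)C(w)\to1\) at infinity. Hence they are finite in number. Countably many local inverse branches \(w_i\) of \(T\) cover all nondegenerate critical points, and
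\[
 2\partial_z\bigl(L_z(w_i(z))\bigr)=\frac{\alpha}{w_i(z)-z}.
\]
Distinct branches thus have heights with distinct gradients. Consequently, for almost every \(z\) the critical heights are pairwise distinct.

Fix such a \(z\) and write \(L=L_z\). This function tends to \(+\infty\) at \(z\) and at infinity. Its \emph{barrier} is the finite number
\[
 B=\inf_{\gamma}\max_\gamma L,
\]
the infimum being taken over cycles winding once about \(z\). If there is a critical point \(w\) of height \(B\), let \(\Pi\) be a small convex open neighborhood of it; otherwise let \(\Pi\) be empty. A partition of unity gives a smooth vector field, compactly supported in \(\C\setminus\{z\}\), along which the derivative of \(L\) is nonpositive everywhere and negative on \(\{L=B\}\setminus\Pi\). Its time-one flow maps the compact set \(\{L\le B\}\) into the open set \(\{L<B\}\cup\Pi\). It therefore maps \(\{L\le B+\eps\}\) into that set for some \(\eps>0\).

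So \(\{L<B\}\cup\Pi\) contains a polygonal cycle winding once about \(z\). We may discard from it all closed curves contained in \(\Pi\). No such cycle lies in \(\{L<B\}\). Hence \(w\) exists and is not a local minimum. It is not a local maximum, since \(L\) is subharmonic. Thus it is a saddle.

Choose real affine coordinates in which \(L=B-x^2+y^2+o(x^2+y^2)\), and take \(\Pi=\{|x|<\delta,\ |y|<\delta/2\}\) and \(I=\{|x|\le\delta,\ y=0\}\). For small \(\delta\), the vertical sides of \(\Pi\) lie in \(\{L<B\}\), and \(x\,\partial_xL<0\) on \(\overline\Pi\cap\{L<B\}\). Moving horizontally and then vertically joins each point of the latter set, within that set, to an endpoint of \(I\). Each passage of the cycle through \(\Pi\) can therefore be replaced by such paths and at most one copy of \(\pm I\). The winding number is unchanged, because \(\overline\Pi\) is convex and misses \(z\). The result has the form \eqref{eq:contour}, and \(N\ne0\) by the definition of \(B\).
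\end{proof}

\begin{example}[Radial densities]\label{ex:radial}
Let \(\rho\) be radial and \(M(r)=\mu(D(0,r))\). Then \(T(w)=w(1-\alpha/M(|w|))\). Let \(w\in O\), \(r=|w|\), and \(M(r)>\alpha\). The radial and angular stretches of \(T\) at \(w\) are positive, so \(J(w)>0\). On the circle through \(w\) centered at \(T(w)\), the modulus has a unique and nondegenerate maximum at \(w\), and so does \(U\). Straightening a short arc shows that \(w\in\Omega\). Comparing the two stretches gives
\[
 |\tau(w)|=\frac{\alpha rM'(r)}{2M(r)(M(r)-\alpha)+\alpha rM'(r)}.
\]
These points carry \(\mu\)-mass \(1-\alpha\), which is the limit of \(n^{-1}\deg P_n^{(m_n)}\).
\end{example}

\section{The heat transform; proof of Theorem~\ref{thm:heat}}\label{sec:heat}

\subsection{Heat flow of regular functions}
For an entire function \(F\), put
\[
 [F](\zeta)=\log|F(\zeta)|-\tfrac12|\zeta|^2 .
\]
Let \(\mathcal E\) be the Fr\'echet space of entire functions for which all the norms \(\sup_\zeta\exp([F](\zeta)-\eps|\zeta|^2)\), \(\eps>0\), are finite. It contains the regular functions by Hartogs' lemma, and the integral \eqref{eq:V} converges on it. Define
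\[
 (E_{b,a}F)(\zeta)=e^{b\zeta}F(\zeta-a),\qquad W_a=e^{-|a|^2/2}E_{\bar a,a}.
\]
Then \([W_aF](\zeta)=[F](\zeta-a)\).

\begin{lemma}[Properties of \(V_\tau\)]\label{lem:V}
The operator \(V_\tau\) is an automorphism of \(\mathcal E\) with inverse \(V_{-\tau}\), and it preserves regularity. With \(b'=(b+\bar\tau a)/s\) and \(a'=(a+\tau b)/s\),
\begin{equation}\label{eq:intertwine}
 V_\tau E_{b,a}=e^{-(\tau b^2+\bar\tau a'^2)/2}E_{b',a'}V_\tau,\qquad
 V_\tau W_a=W_{S_\tau a}V_\tau .
\end{equation}
Moreover, with \(\kappa=(1-|\tau|)/4\) and \(K\) depending only on \(\tau\),
\begin{equation}\label{eq:propagation}
 [V_\tau F](S_\tau a)\le K+\sup_\zeta\bigl([F](\zeta)-\kappa|\zeta-a|^2\bigr)
 \qquad(a\in\C).
\end{equation}
\end{lemma}
\begin{proof}
The first identity in \eqref{eq:intertwine} follows by shifting the line of integration in \eqref{eq:V} by \(ib\sqrt\tau\). The second follows from the first, because \(|S_\tau a|^2=|a|^2+\tau\bar a^2+\bar\tau(S_\tau a)^2\). For \(a=0\), inequality \eqref{eq:propagation} is obtained by taking absolute values in \eqref{eq:V}. The general case is this inequality applied to \(W_{-a}F\).

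If \([F]\le K'+\eps|\zeta|^2\) with \(\eps\le\kappa/2\), then \eqref{eq:propagation} gives \([V_\tau F](S_\tau a)\le K+K'+2\eps|a|^2\). So \(V_\tau\) is continuous on \(\mathcal E\). A Gaussian integral gives \(V_{-\tau}V_\tau1=1\), and \(V_{-\tau}V_\tau\) commutes with every \(W_a\). It therefore fixes all exponentials \(e^{b\zeta}\). Differentiation in \(b\) shows that it fixes all polynomials. These are dense, since the Fej\'er means of the Taylor series converge in \(\mathcal E\). Hence \(V_{-\tau}V_\tau\) is the identity.

Finally, let \(F\) be regular and \(G=V_\tau F\). Let \(v\) be a subsequential limit of \(r^{-2}[G](r\,\cdot)\), so that \(v\le0\) and \(v+|\zeta|^2/2\) is subharmonic or identically \(-\infty\). Suppose \(v(y)<0\). By Hartogs' lemma, \([G]\le-\theta r^2\) on \(D(ry,2\theta r)\) along the subsequence, for some \(\theta>0\). Also \([G](\zeta)\le o(|\zeta|^2)\). Apply \eqref{eq:propagation} to \(F=V_{-\tau}G\) with \(a\in D(ry,\theta r)\). It gives \([F]\le-\theta'r^2\) on \(S_{-\tau}D(ry,\theta r)\) for some \(\theta'>0\), contrary to the regularity of \(F\). Thus \(v=0\), and \(G\) is regular.
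\end{proof}

If two regular functions have the same divisor, their ratio is \(e^g\), where the mean of \(|\Ree g|\) over \(D(0,r)\) is \(o(r^2)\). Hence \(g\) is affine. To record its linear coefficient, put
\[
 \beta_r(F)=2\partial(\psi_r*\log|F|)(0)=2\partial(\psi_r*[F])(0).
\]
For regular \(F\) and fixed \(a,b\in\C\),
\begin{equation}\label{eq:beta}
 \beta_r(e^{b\zeta}F)=\beta_r(F)+b,\qquad \beta_r(W_{ra}F)=o(r)\quad(r\to\infty).
\end{equation}
The second relation holds because \(|\beta_r(W_{ra}F)|\le Kr^{-3}\int_{D(-ra,r)}|[F]|\dd^2\zeta\).

\subsection{The stationary process}
In general \(F_\xi\) cannot be chosen so that translating \(\xi\) by \(a\) corresponds to applying \(W_a\). For the Poisson process this reflects the nonexistence of a stationary electric field; compare \cite{SWY}. We avoid a choice by integrating over all linear coefficients.

Let \(\mathcal R\) be the standard Borel space of regular functions modulo nonzero constant factors. The map \(F\mapsto(\divz F,\beta_1(F))\) is a Borel bijection of \(\mathcal R\) onto \(\Xreg\times\C\). By the Lusin--Souslin theorem, \(\Xreg\) is Borel and the inverse map is Borel. In particular, measurable choices of \(F_\xi\) exist.

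\begin{proof}[Proof of Theorem~\ref{thm:heat}]
The case \(\tau=0\) is immediate, so let \(\tau\ne0\). Define the \emph{lift} \(\PP^\sharp\) as the image of \(\dd\PP(\xi)\dd^2b\) under \((\xi,b)\mapsto e^{b\zeta}F_\xi\). It is a \(\sigma\)-finite measure on \(\mathcal R\), independent of the choice of \(F_\xi\). Since \(\PP\) is stationary, \(\PP^\sharp\) is invariant under every \(E_{b,a}\). By \eqref{eq:intertwine}, so is its image under \(V_\tau\).

By Fubini's theorem, a \(\sigma\)-finite measure on \(\Xreg\times\C\) that is invariant under translations of the second factor is a product with area measure. Therefore
\begin{equation}\label{eq:lift}
 (V_\tau)_*\PP^\sharp=\QQ^\sharp
\end{equation}
for a unique measure \(\QQ\) on \(\Xreg\), and \(\QQ\) is translation invariant. It is a countable sum of finite measures, so Tonelli's theorem applies to it. We must show that its mass is one.

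Put \(\Lambda b=(b-\bar\tau\bar b)/s\). This real-linear map preserves area. By \eqref{eq:intertwine}, in \(\mathcal R\) we have
\begin{equation}\label{eq:shift}
 V_\tau(e^{b\zeta}F)=e^{(\Lambda b)\zeta}\,W_{\tau b/s}V_\tau F .
\end{equation}
Let \(\Sigma=\Lambda D(0,1)\). By \eqref{eq:beta}, the restriction of \(\QQ^\sharp\) to \(\{\beta_\ell\in\ell\Sigma\}\) projects to \(\pi\ell^2\QQ\). Inserting \eqref{eq:lift} and \eqref{eq:shift}, we obtain, for every Borel \(\Phi\ge0\) and every \(\ell>0\),
\begin{equation}\label{eq:Q}
 \int\Phi\dd\QQ=\frac1\pi\iint\Phi\Bigl(\divz V_\tau F_\xi+\frac{\ell\tau b}s\Bigr)
 \chi_\ell(\xi,b)\dd^2b\dd\PP(\xi).
\end{equation}
Here \(\chi_\ell\) is the indicator of the condition \(\ell^{-1}\beta_\ell\bigl(V_\tau(e^{\ell b\zeta}F_\xi)\bigr)\in\Sigma\). The function \(V_\tau F_\xi\) is regular, so the expression in this condition tends to \(\Lambda b\), by \eqref{eq:beta} and \eqref{eq:shift}. Hence
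\[
 \chi_\ell(\xi,b)\longrightarrow\mathbf 1_{\{|b|<1\}}\qquad(|b|\ne1).
\]
Fatou's lemma gives \(\QQ(\X)\ge\PP(\X)\). The same argument applied to \(\PP^\sharp=(V_{-\tau})_*\QQ^\sharp\) gives the reverse inequality. Thus \(\QQ\) is a regular process.

By Scheff\'e's lemma, \(\chi_\ell\) now converges in \(L^1(\dd^2b\dd\PP)\). Formula \eqref{eq:Q} then proves (i) with \(\Heat_\tau\PP=\QQ\), and \eqref{eq:lift} proves (ii).

For (iii), let \(a\) be a period of \(\divz F\), with \(F\) regular. Then \(W_aF=e^{b\zeta}F\) in \(\mathcal R\) for some \(b\), and hence \(W_{ja}F=e^{jb\zeta}F\) for \(j\ge1\). By \eqref{eq:beta}, \(jb=\beta_j(W_{ja}F)-\beta_j(F)=o(j)\), so \(b=0\). By \eqref{eq:intertwine}, \(S_\tau a\) is a period of \(\divz V_\tau F\). Using \(V_{-\tau}\) as well, we see that \(S_\tau\) maps the period group of \(\divz F\) onto that of \(\divz V_\tau F\). A configuration of density \(1/\pi\) is a translate of a lattice exactly when its period group is a lattice of covolume \(\pi\), and \(S_\tau\) preserves covolume. Both properties in (iii) are translation invariant, so (i) completes the proof.
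\end{proof}

\section{The local limit at a fixed ratio; proof of Theorem~\ref{thm:main}}\label{sec:local}
Assumption \eqref{eq:law} allows the Cauchy transform of \(\mu_n\) to differ from \(C\) by much more than \(n^{-1/2}\). The roots near \(w\) therefore need not govern the zeros near \(T(w)\) itself. We replace \(T\) by an empirical saddle map \(T_n\), prove a pointwise limit for \(T_n\), and show that the replacement has little effect on spatial averages.

Fix \(w_0\in\Omega_+\). Choose \(\delta\) so small that the closure of \(D(w_0,4\delta)\) lies in \(\Omega_+\), and that on it \(T\) is bi-Lipschitz and \(|C-C(w_0)|<|C(w_0)|/2\). Bound the remainder in \eqref{eq:taylor} near \(w_0\) by \(\varpi(|h|)|h|^2\), where \(\varpi\) is increasing and \(\varpi(0+)=0\). Let \(D\) be a disk centered at \(w_0\) of radius at most \(\delta/4\). If \(\alpha>0\), we take \(\nu,c,\delta,D\) as in Lemma~\ref{lem:persist}, with \(\delta\) small in terms of \(c\). All these choices precede that of the small number \(\eps\) below.

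\subsection{Good points and the empirical saddle map}
Put
\[
 v_{n,r}=\psi_{r/\sqrt n}*\bigl(\tfrac1n\log|P_n|\bigr)-U.
\]
Weak convergence with a common compact support gives \(n^{-1}\log|P_n|\to U\) in \(L^1_{\loc}\). Hence \(v_{n,r}\to0\) in \(L^1_{\loc}\) for fixed \(r\).

\begin{lemma}[Good points]\label{lem:good}
For every \(\eps>0\) there are radii \(r_0,r_1,\dots\) and Borel sets \(G_n\subset D\) with the following properties.

\smallskip\noindent
{\rm(a)} \(\Area(D\setminus G_n)\le3\eps\) for large \(n\).

\smallskip\noindent
{\rm(b)} For each \(j\ge0\) and all sufficiently large \(n\), the function \(v=v_{n,r_j}\) satisfies
\begin{equation}\label{eq:good}
 |v(w+h)-v(w)-\nabla v(w)\cdot h|\le2^{-j}\eps|h|^2\qquad(w\in G_n,\ |h|\le\delta).
\end{equation}

\noindent
{\rm(c)} \(\sup_{G_n}\bigl(|v_{n,r_0}|+|\nabla v_{n,r_0}|\bigr)\to0\).
\end{lemma}
\begin{proof}
Put \(D'=D(w_0,2\delta)\). Since \(\Delta v_{n,r}=2\pi(\psi_{r/\sqrt n}*\mu_n-\rho)\), the interior \(L^2\) estimate for the Laplacian and \eqref{eq:law} give
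\begin{equation}\label{eq:W22}
 \liminf_{r\to\infty}\limsup_{n\to\infty}\|v_{n,r}\|_{W^{2,2}(D')}=0.
\end{equation}

We use a classical estimate of Calder\'on--Zygmund type. Let \(v\) be twice continuously differentiable on \(D'\), let \(w\in D\), and let \(\mathcal M(w)\) be the supremum of the means of \(|\nabla^2v|^2\) over the disks \(D(w,\ell)\), \(\ell\le\delta\). Put \(g(h)=v(w+h)-v(w)-\nabla v(w)\cdot h\). Taylor's formula gives
\[
 |g(h)|\le|h|^2\int_0^1|\nabla^2v(w+th)|\dd t .
\]
So the mean of \(|g|\) over \(D(0,\ell)\) is at most \(\ell^2\mathcal M(w)^{1/2}\). The embedding \(W^{2,2}\subset L^\infty\), scaled to this disk, now yields
\[
 |g(h)|\le K|h|^2\mathcal M(w)^{1/2}\qquad(|h|\le\delta).
\]
By the Hardy--Littlewood inequality, \(\Area\{w\in D:\mathcal M(w)>\theta\}\le K\theta^{-1}\|\nabla^2v\|_{L^2(D')}^2\).

By \eqref{eq:W22}, we can thus choose \(r_j\) and an increasing sequence \(n_j\) such that, for \(n\ge n_j\), the inequality in \eqref{eq:good} holds outside a subset of \(D\) of area at most \(2^{-j}\eps\). Remove these subsets for all \(j\) with \(n_j\le n\). The sequence \(v_{n,r_0}\) is bounded in \(W^{2,2}(D')\) and tends to zero in \(L^1(D')\), hence also in \(W^{1,2}(D')\). Removing a further set of area \(o(1)\) gives (c).
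\end{proof}

Define
\[
 C_n=C+2\partial v_{n,r_0},\qquad \alpha_n=\frac{m_n+1}n,\qquad
 T_n(w)=w-\frac{\alpha_n}{C_n(w)}.
\]
The function \(C_n\) is smooth. By (c), \(T_n-T\to0\) uniformly on \(G_n\).

\begin{lemma}[Change of variables]\label{lem:change}
Let \(\eps\) be small. For all large \(n\) and every Borel function \(\Psi\) vanishing outside \(T(D)\), with \(|\Psi|\le1\),
\[
 \left|\int\Psi\dd^2z-\int_{G_n}\Psi(T_n(w))J(w)\dd^2w\right|\le K\eps,
\]
where \(K\) does not depend on \(\eps\).
\end{lemma}
\begin{proof}
Let \(v=v_{n,r_0}\), let \(w,w'\in G_n\), and put \(\ell=|w-w'|\le\delta/2\). By \eqref{eq:good}, the affine Taylor polynomials of \(v\) at \(w\) and \(w'\) differ by at most \(5\eps\ell^2\) on \(D(w,\ell)\). Hence \(|\nabla v(w)-\nabla v(w')|\le5\eps\ell\). Together with (c), this shows that \(T_n-T\) has Lipschitz constant \(O(\eps)\) on \(G_n\). Since \(T\) is bi-Lipschitz, \(T_n\) is injective on \(G_n\).

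Inequality \eqref{eq:good} also gives \(|\nabla^2v|=O(\eps)\) on \(G_n\), so the Jacobian of \(T_n\) there is \(J+O(\eps)\). Consequently
\[
 \int_{T_n(G_n)}\Psi\dd^2z=\int_{G_n}(\Psi\circ T_n)J\dd^2w+O(\eps),\qquad
 \Area T_n(G_n)\ge\Area T(D)-O(\eps).
\]
The set \(T_n(G_n)\) lies in an \(o(1)\)-neighborhood of \(T(D)\). It therefore covers \(T(D)\) up to a set of area \(O(\eps)\).
\end{proof}

\subsection{The one-saddle asymptotic among the roots}
\begin{proposition}[The pointwise limit]\label{prop:pointwise}
Let \(\eps\) be small. Suppose that, along some sequence of indices, \(w_n\in G_n\), \(w_n\to w\), and \(\xi_n(w_n)\to\xi\). Then \(\xi\in\Xreg\). Let \(F\) be a regular function with divisor \(\xi\) and \(\beta_{\lambda(w)r_0}(F)=0\). Then, along the same sequence,
\[
 \sum_{P_n^{(m_n)}(x)=0}\delta_{\lambda(w)\sqrt n\,(x-T_n(w_n))/\sigma(w)}
 \longrightarrow\divz V_{\tau(w)}F .
\]
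\end{proposition}
\begin{proof}
The function \(F\) is unique up to a constant factor, so we may pass to subsequences freely. Write \(\lambda_n=\lambda(w_n)\), \(A_n=\partial C(w_n)\), \(C_n=C_n(w_n)\), and \(u_n=(U+v_{n,r_0})(w_n)\). The symbols \(\lambda,A,p,\tau,\sigma\) denote values at \(w\). Define an entire function \(F_n\) by
\begin{equation}\label{eq:Fn}
 P_n(w_n+h)=\exp\Bigl(n\bigl(u_n+C_nh+\tfrac12A_nh^2\bigr)\Bigr)F_n(\zeta),
 \qquad \zeta=\lambda_n\sqrt n\,h .
\end{equation}
Its divisor is \(\xi_n(w_n)\).

\smallskip
\emph{The limiting function.} Let \(\ell_{n,j}\) be the affine Taylor polynomial at the origin of \(\psi_{\lambda_nr_j}*\log|F_n|\). Radial smoothing leaves harmonic functions unchanged. Hence \(\ell_{n,0}=0\), and \eqref{eq:taylor} and \eqref{eq:good} give, for each \(j\) and large \(n\),
\begin{equation}\label{eq:two-sided}
 \Bigl|\bigl(\psi_{\lambda_nr_j}*\log|F_n|\bigr)(\zeta)-\ell_{n,j}(\zeta)-\tfrac12|\zeta|^2\Bigr|
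 \le\bigl(2^{-j}\eps+\varpi(|h|)\bigr)\frac{|\zeta|^2}{\lambda_n^2}\qquad(|h|\le\delta).
\end{equation}
A subharmonic function is at most its radial smoothing. The case \(j=0\) therefore gives
\begin{equation}\label{eq:dominate}
 \log|F_n(\zeta)|\le n\bigl(\tfrac12\lambda_n^2+\eps+\varpi(\delta)\bigr)|h|^2\qquad(|h|\le\delta).
\end{equation}
It also gives \(\max_{|\zeta|\le\lambda_nr_0}|F_n|\ge1\). A subsequence of \(F_n\) thus converges locally uniformly to an entire function \(F\not\equiv0\). Its divisor is \(\xi\), and \(\log|F_n|\to\log|F|\) in \(L^1_{\loc}\).

Letting \(n\to\infty\) in \eqref{eq:two-sided}, we find that \(\psi_{\lambda r_j}*\log|F|\) differs from \(|\zeta|^2/2\) plus an affine function by at most \(2^{-j}\eps\lambda^{-2}|\zeta|^2\). The functions \(r^{-2}\log|F(r\,\cdot)|\) are therefore relatively compact in \(L^1_{\loc}\) as \(r\to\infty\). Each of their limits differs from \(|\zeta|^2/2\) by at most \(2^{-j}\eps\lambda^{-2}|\zeta|^2\), for every \(j\). So \(F\) is regular. Since \(\ell_{n,0}=0\), we also have \(\beta_{\lambda r_0}(F)=0\).

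\smallskip
\emph{The case \(\alpha>0\).} Put \(m=m_n\), \(z_n=T_n(w_n)\), and \(d_n=w_n-z_n=\alpha_n/C_n\). Let \(k=\sigma\zeta'/(\lambda\sqrt n)\), with \(\zeta'\) in a compact set. Cauchy's formula gives
\[
 \frac{P_n^{(m)}(z_n+k)}{m!}=\frac1{2\pi i}\oint\frac{P_n(x)\dd x}{(x-z_n-k)^{m+1}},
\]
where we use the cycle of Lemma~\ref{lem:persist} for the point \(w_n\). Set
\[
 \mathcal N_n=e^{n(u_n+C_nk)}d_n^{-m-1}.
\]
By Lemma~\ref{lem:good}(c), \(n^{-1}\log|\mathcal N_n|\to L_{T(w)}(w)\). Hartogs' lemma and \eqref{eq:gap} show that the integral over \(\gamma_{w_n}\) is exponentially smaller than \(\mathcal N_n\).

On the segment write \(x=w_n+h\), and put \(p_n=C_n^2/\alpha_n\), so that \(p_n\to p\). Expand \(\log(1+(h-k)/d_n)\) and use \eqref{eq:Fn}. The terms linear in \(h\) cancel, and the integrand becomes
\[
 \mathcal N_n\,F_n(\zeta)\exp\Bigl(\frac n2\bigl(A_nh^2+p_n(h-k)^2\bigr)+O\bigl(n|h-k|^3\bigr)\Bigr).
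\]
By \eqref{eq:dominate}, its modulus divided by \(|\mathcal N_n|\) is at most
\[
 \exp\Bigl(n|h|^2\bigl(Q_{w_n}(\nu)+\eps+\varpi(\delta)+K\delta+o(1)\bigr)+O\bigl(1+\sqrt n\,|h|\bigr)\Bigr),
\]
with \(K\) independent of \(\delta\). We take \(\delta\) and \(\eps\) so small that \(\eps\), \(\varpi(\delta)\), and \(K\delta\) are all less than \(c\). The bound is then an integrable Gaussian in \(\zeta\). Dominated convergence gives, locally uniformly in \(\zeta'\),
\begin{equation}\label{eq:limit-integral}
 \frac{2\pi i\lambda_n\sqrt n}{N\,m!\,\mathcal N_n}P_n^{(m)}(z_n+k)\longrightarrow
 \int_{\nu\R}F(\zeta)\exp\frac{A\zeta^2+p(\zeta-\sigma\zeta')^2}{2\lambda^2}\dd\zeta .
\end{equation}

By \eqref{eq:DT}, the exponent on the right equals \((\zeta-s\zeta')^2/(2\tau)\) plus a multiple of \(\zeta'^2\). The line \(\nu\R\) lies in the double sector \(\{|\zeta|^2+\Ree(\zeta^2/\tau)<0\}\), whose bisector is \(i\sqrt\tau\,\R\). Since \(F\in\mathcal E\), the integrand has Gaussian decay in every closed subsector. We may therefore move the line to \(s\zeta'+i\sqrt\tau\,\R\). The right side of \eqref{eq:limit-integral} is thus \(V_\tau F(\zeta')\) times a zero-free entire function. It is not identically zero, because \(V_\tau\) is invertible. Hurwitz's theorem proves the assertion.

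\smallskip
\emph{The case \(\alpha=0\).} Keep the same notation, now with \(\sigma=1\) and \(d_n\to0\), and put \(\widetilde F_n(h)=e^{nA_nh^2/2}F_n(\lambda_n\sqrt n\,h)\). Cauchy's formula on the circle of radius \(|d_n|\) about \(z_n+k\) gives
\[
 \frac{P_n^{(m)}(z_n+k)}{m!\,d_n\mathcal N_n}
 =\frac1{2\pi}\int_{-\pi}^{\pi}e^{(m+1)(e^{i\theta}-1)-im\theta}\,
 \widetilde F_n\bigl(k+d_n(e^{i\theta}-1)\bigr)\dd\theta .
\]
With \(\widetilde F_n\) replaced by one, the right side equals \(e^{-m-1}(m+1)^m/m!\), which is comparable to \((m+1)^{-1/2}\). Since \(n|d_n|^2=o(m+1)\), inequality \eqref{eq:dominate} bounds the integrand by \(K\exp(-\frac12(m+1)(1-\cos\theta))\). For \(\theta=O((m+1)^{-1/2})\) we have \(\sqrt n\,d_n(e^{i\theta}-1)\to0\). Hence replacing the last factor by \(\widetilde F_n(k)\) causes an error \(o((m+1)^{-1/2})\). After division by a zero-free factor, the derivative therefore converges locally uniformly to \(F(\zeta')=V_0F(\zeta')\). Hurwitz's theorem applies again.
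\end{proof}

\subsection{Averaging over the base point}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For compact \(E\subset\Omega_+\), the integral over \(E\) of \(\xi_n(w)(D(0,R))\) is at most \(\pi R^2/\min_E\lambda^2\). This gives tightness, and disintegration gives subsequential local limits.

Let \((\PP_w)\) be such a limit, and fix \(y\in\C\). Replacing \(\xi_n(w)\) by \(\xi_n(w+y/\sqrt n)\) changes the left side of \eqref{eq:local} by \(o(1)\). In the limit it translates the configuration by \(-\lambda(w)y\). Taking a countable dense set of \(y\) shows that \(\PP_w\) is stationary for almost every \(w\).

By a partition of unity, the remaining assertions of (i) and (ii) need only be proved on one disk \(D\) as above. Fix \(\varphi\) with compact support in \(D\) and a bounded continuous \(\Phi\). Pass to a subsequence along which
\[
 \int\varphi(w)\Phi(\eta_n(w))\dd^2w\longrightarrow\mathcal I .
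\]
Fix a small \(\eps\) and take the sets \(G_n\) of Lemma~\ref{lem:good}. If \(w\) is uniform in \(D\), the triple \((w,\xi_n(w),\mathbf 1_{G_n}(w))\) converges in law along a further subsequence. By Skorokhod's theorem we may realize this convergence almost surely. With probability \(1-O(\eps)\) the third coordinate is eventually one, and then Proposition~\ref{prop:pointwise} applies. In particular, the limiting configuration lies in \(\Xreg\) with probability \(1-O(\eps)\). Since \(\eps\) is arbitrary, (i) follows.

Define \(\Psi_n\) on \(T(D)\) by
\[
 \Psi_n(T(w))=\frac{\varphi(w)\Phi(\eta_n(w))}{J(w)},
\]
and extend it by zero. Then \(\int\Psi_n\dd^2z\to\mathcal I\). For fixed \(y\in\C\), Lemma~\ref{lem:change} applied to a translate of \(\Psi_n\) gives, for large \(n\),
\[
 \int\Psi_n\dd^2z=\int_{G_n}\Psi_n\bigl(T_n(w)+y/\sqrt n\bigr)J(w)\dd^2w+O(\eps).
\]
If \(w_n\in G_n\) tends to \(w\in D\), then \(T^{-1}(T_n(w_n)+y/\sqrt n)\) also tends to \(w\). Proposition~\ref{prop:pointwise} and bounded convergence therefore yield
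\[
 \left|\mathcal I-\int\varphi(w)\int
 \Phi\Bigl(\divz V_{\tau(w)}F^w_\xi-\frac{\lambda(w)y}{\sigma(w)}\Bigr)\dd\PP_w(\xi)\dd^2w\right|\le K\eps .
\]
Here \(F^w_\xi\) has divisor \(\xi\) and is normalized by \(\beta_{\lambda(w)r_0}=0\). The constant \(K\) depends on neither \(y\) nor \(\eps\).

Average this inequality over \(y\in D(0,\ell)\) and let \(\ell\to\infty\). By Theorem~\ref{thm:heat}(i),
\[
 \left|\mathcal I-\int\varphi(w)\int\Phi\dd(\Heat_{\tau(w)}\PP_w)\dd^2w\right|\le K\eps .
\]
Letting \(\eps\to0\) identifies \(\mathcal I\) and proves (ii).

The same proof works along any subsequence. If \(\eta_n\) has the local limit \((\QQ_w)\), then every subsequential local limit of \(\xi_n\) satisfies \(\Heat_{\tau(w)}\PP_w=\QQ_w\) almost everywhere. Parts (ii) and (iii) of Theorem~\ref{thm:heat} now give (iii).
\end{proof}

\section{Random roots; proof of Theorem~\ref{thm:random}}\label{sec:random}
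Part (i) of Theorem~\ref{thm:random} amounts to checking the hypotheses of Theorem~\ref{thm:main}. For part (ii) we show that \(V_\tau\) transports the function \([F]\) by the linear map \(S_\tau\), with an error smaller than its fluctuations. Write \(\langle a\rangle=1+|a|\) and \(S=S_\tau\).

\subsection{Transport of the potential}
\begin{lemma}\label{lem:transport}
Let \(F\not\equiv0\) be entire, and suppose that \(f=\psi*[F]\) satisfies
\begin{equation}\label{eq:gradient}
 |\nabla f(\zeta)|\le K\langle\zeta\rangle^{1/4}.
\end{equation}
Then \(F\) is regular, and \(g=[V_\tau F]\) satisfies
\[
 \frac1{r^2}\int_{D(0,r)}|g(Sa)-f(a)|\dd^2a=O(r^{1/2})\qquad(r\to\infty).
\]
\end{lemma}
\begin{proof}
Subharmonicity gives \([F]\le f+\frac12\). Together with \(f(\zeta)=o(|\zeta|^2)\), this proves regularity, as in Proposition~\ref{prop:pointwise}. For every \(\theta>0\), \eqref{eq:gradient} implies
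\[
 |f(y)-f(a)|\le\theta|y-a|^2+K_\theta\langle a\rangle^{1/2}.
\]
Hence \eqref{eq:propagation} gives \(g(Sy)\le f(y)+K\langle y\rangle^{1/2}\). Therefore, for every \(\theta>0\),
\begin{equation}\label{eq:upper}
 g(Sy)\le f(a)+\theta|y-a|^2+K_\theta\langle a\rangle^{1/2}\qquad(a,y\in\C).
\end{equation}

Within distance one of \(a\) there is a point where \([F]\ge f(a)\). Applying \eqref{eq:propagation} to \(F=V_{-\tau}(V_\tau F)\) at that point gives
\[
 f(a)\le K+\sup_y\bigl(g(Sy)-\kappa'|y-a|^2\bigr)
\]
for some \(\kappa'>0\). Compare this with \eqref{eq:upper} for \(\theta=\kappa'/2\). We obtain a point \(y\) with \(|y-a|\le K\langle a\rangle^{1/4}\) and \(g(Sy)\ge f(a)-K\).

Let \(|a|\le r\), and let \(\ell\) be a large fixed multiple of \(r^{1/4}\), so that \(D(Sy,2\ell)\supset D(Sa,\ell)\). Since \(g+|\zeta|^2/2\) is subharmonic, the mean of \(g\) over \(D(Sy,2\ell)\) is at least \(f(a)-K-\ell^2\). On that disk \(g\le f(a)+O(r^{1/2})\) and \(f\circ S^{-1}=f(a)+O(r^{1/2})\). The mean of \(|g-f\circ S^{-1}|\) over \(D(Sa,\ell)\) is therefore \(O(r^{1/2})\). Covering \(SD(0,r)\) by \(O(r^2/\ell^2)\) such disks proves the lemma.
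\end{proof}

\subsection{The entire function with Poisson zeros}
Let \(\xi\) have law \(\Poi\), put \(\tilde\xi=\xi-\pi^{-1}\mathrm d^2x\), and define
\[
 F_\xi(\zeta)=\prod_{|x|\le1}(\zeta-x)\ \lim_{R\to\infty}\prod_{1<|x|\le R}\Bigl(1-\frac\zeta x\Bigr)e^{\zeta/x},
\]
where \(x\) runs over the points of \(\xi\). Over \(|x|>1\), the series \(\sum|x|^{-3}\) has finite mean, and the partial sums of \(\sum x^{-2}\) form an \(L^2\)-bounded martingale in \(R\). So the product converges locally uniformly almost surely.

\begin{lemma}\label{lem:poisson}
Almost surely \(F_\xi\) satisfies \eqref{eq:gradient} with a random constant \(K\). Moreover,
\begin{equation}\label{eq:stochastic}
 (\psi*[F_\xi])(\zeta)=-\frac12+\int\mathsf k(\zeta,x)\dd\tilde\xi(x),
\end{equation}
where the integral converges in mean square and
\[
 \mathsf k(\zeta,x)=(\psi*\log|\cdot|)(\zeta-x)-\mathbf 1_{\{|x|>1\}}\bigl(\log|x|-\Ree(\zeta/x)\bigr).
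\]
\end{lemma}
\begin{proof}
Inside a large disk centered at the origin, the logarithmic potential of \(\pi^{-1}\mathrm d^2x\) on that disk is \(|\zeta|^2/2\) plus its value at the origin. Also \(\pi^{-1}\int_{|x|\le1}\log|x|\dd^2x=-\frac12\), and \(\mathsf k(\zeta,x)=O(|x|^{-2})\) for bounded \(\zeta\). This gives \eqref{eq:stochastic}.

The \(\zeta\)-derivatives of \(\mathsf k\) of orders one, two, and three are uniformly bounded. Their squared \(L^2\) norms in \(x\) are \(O(\log(2+|\zeta|))\). For \(j\ge2\), the \(j\)th cumulant of \(\int u\dd\tilde\xi\) is \(\pi^{-1}\int u^j\dd^2x\). Together with the Sobolev inequality, this bounds every moment of \(\sup_{D(\zeta,1)}|\nabla(\psi*[F_\xi])|\) by a constant times a power of \(\log(2+|\zeta|)\). Markov's inequality and the Borel--Cantelli lemma, applied at the integer points, give \eqref{eq:gradient}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
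For independent roots and distinct \(w,w'\in\Omega_+\), the pair \((\xi_n(w),\xi_n(w'))\) converges in law to two independent copies of \(\Poi\). The numbers of points in a fixed disk have bounded moments of all orders, locally uniformly in \(w\). The same statements hold for Ginibre eigenvalues, with \(\Gin\) in place of \(\Poi\), by convergence and off-diagonal decay of the determinantal kernel. In that case the spectral radius also tends to one in probability; see \cite{HKPV} for this ensemble.

Computing the first two moments proves \eqref{eq:local} for \(\xi_n\) in probability. Since
\[
 (\psi_{r/\sqrt n}*\mu_n)(w)=\lambda(w)^2\int\psi_{\lambda(w)r}\dd\xi_n(w),
\]
the same computation applies to the square of the norm in \eqref{eq:law}. It converges in probability to the integral over \(E\) of the variance of \(\lambda^2\int\psi_{\lambda r}\dd\xi\). This is at most \(\|\psi\|_2^2/r^2\), because a determinantal process with Hermitian kernel has at most the Poisson variance. Take integer values of \(r\) and countably many test functions and compact sets. Every subsequence then has a further subsequence along which all hypotheses of Theorem~\ref{thm:main} hold almost surely. This proves (i).

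For (ii), use \eqref{eq:Q} with \(\ell=1\); the case \(\tau=0\) is classical. It represents \(\eta\) as \(\divz V_\tau(e^{b\zeta}F_\xi)\), where the law of \((\xi,b)\) is absolutely continuous with respect to \(\dd\Poi(\xi)\dd^2b\). By Lemma~\ref{lem:poisson}, Lemma~\ref{lem:transport} applies almost surely to \(F=e^{b\zeta}F_\xi\). In its notation, and with \(\chi=(\Delta\varphi)\circ S\), the statistic in (ii) equals
\[
 \frac1{2\pi r}\int\Delta\varphi(y)\,g(ry)\dd^2y
 =\frac1{2\pi r}\int\chi(a)f(ra)\dd^2a+O(r^{-1/2}).
\]
The function \(\chi\) is orthogonal to all affine functions. Hence \(b\) drops out of the last integral, and the function
\[
 \phi=\frac1{2\pi}\,\chi*\log|\cdot|
\]
is smooth and \(O(|x|^{-2})\) at infinity. By \eqref{eq:stochastic}, the main term is
\[
 Z_r=\frac1r\int(\psi_{1/r}*\phi)(x/r)\dd\tilde\xi(x).
\]

Under \(\Poi\), the cumulants of \(Z_r\) converge to those of a centered Gaussian variable with variance \(\pi^{-1}\|\phi\|_2^2\). The contribution of any fixed disk to \(Z_r\) tends to zero, and the rest is independent of the points in that disk. Every probability density with respect to \(\Poi\) is an \(L^1\) limit of densities depending only on the points in a disk. The limit law of \(Z_r\) is therefore the same under our absolutely continuous law of \(\xi\).

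The map \(S\) is symmetric and has determinant one. Thus \(\Delta\phi=\chi\) gives \(\widehat\phi(Sk)=|k|^2|Sk|^{-2}\widehat\varphi(k)\), where
\[
 \frac{|k|^2}{|Sk|^2}=\frac{1-|\tau|^2}{|1+\tau\bar k/k|^2}.
\]
Plancherel's theorem gives \eqref{eq:variance}. The last expression is the Poisson kernel of the unit disk as a function of \(\bar k/k\). It determines \(\tau\), and the angular mean of its square is
\[
 \sum_{j\in\mathbb Z}|\tau|^{2|j|}=\frac{1+|\tau|^2}{1-|\tau|^2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHS} R.~B\o gvad, C.~H\"agg, and B.~Shapiro, \emph{Rodrigues' descendants of a polynomial and Boutroux curves}, arXiv:2107.05710.

\bibitem{FR} D.~W. Farmer and R.~C. Rhoades, \emph{Differentiation evens out zero spacings}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem{FY} R.~Feng and D.~Yao, \emph{Zeros of repeated derivatives of random polynomials}, Anal. PDE \textbf{12} (2019).

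\bibitem{Fo} G.~B. Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.

\bibitem{GK} V.~Gorin and V.~Kleptsyn, \emph{Universal objects of the infinite beta random matrix theory}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem{HS} C.~H\"agg and B.~Shapiro, \emph{The full shadow of a polynomial I. The limiting core and the transient set}, arXiv:2610.09602.

\bibitem{HHJK1} B.~C. Hall, C.-W. Ho, J.~Jalowy, and Z.~Kabluchko, \emph{Roots of polynomials under repeated differentiation and repeated applications of fractional differential operators}, arXiv:2312.14883.

\bibitem{HHJK2} B.~C. Hall, C.-W. Ho, J.~Jalowy, and Z.~Kabluchko, \emph{The heat flow, GAF, and \(SL(2;\R)\)}, arXiv:2304.06665.

\bibitem{HP} B.~C. Hall and D.~Perales, \emph{Repeated differentiation of deterministic polynomials with asymptotically radial root distributions}, arXiv:2607.16954.

\bibitem{Ha} B.~Hanin, \emph{Pairing of zeros and critical points for random polynomials}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{53} (2017).

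\bibitem{Ho} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{HK} J.~Hoskins and Z.~Kabluchko, \emph{Dynamics of zeroes under repeated differentiation}, arXiv:2010.14320.

\bibitem{HKPV} J.~B. Hough, M.~Krishnapur, Y.~Peres, and B.~Vir\'ag, \emph{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}, American Mathematical Society, 2009.

\bibitem{Ja} J.~Jalowy, \emph{Heat flow and repeated differentiation of polynomials with i.i.d. roots}, arXiv:2609.24867.

\bibitem{KS} Z.~Kabluchko and H.~Seidel, \emph{Distances between zeroes and critical points for random polynomials with i.i.d. zeroes}, Electron. J. Probab. \textbf{24} (2019).

\bibitem{LS} T.~Lebl\'e and S.~Serfaty, \emph{Large deviation principle for empirical fields of Log and Riesz gases}, Invent. Math. \textbf{210} (2017).

\bibitem{NV} J.~Najnudel and T.~Vu, \emph{Root dynamics of differentiated polynomials with rotationally invariant structure}, arXiv:2607.05054.

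\bibitem{OR} S.~O'Rourke, \emph{Repeated differentiation of random polynomials with i.i.d. rotationally invariant roots}, arXiv:2609.23909.

\bibitem{OS} S.~O'Rourke and S.~Steinerberger, \emph{A nonlocal transport equation modeling complex roots of polynomials under differentiation}, arXiv:1910.12161.

\bibitem{PS} R.~Pemantle and S.~Subramanian, \emph{Zeros of a random analytic function approach perfect spacing under repeated differentiation}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{SWY} M.~Sodin, A.~Wennman, and O.~Yakir, \emph{The random Weierstrass zeta function I. Existence, uniqueness, fluctuations}, J. Stat. Phys. \textbf{190} (2023).

\bibitem{Zhu} H.~Zhu, \emph{Convergence for small-order derivatives of random polynomials with independent roots}, arXiv:2609.15984.

\end{thebibliography}
\end{document}
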